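\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\CFK}{\mathcal{CFK}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\PD}{\mathit{PD}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frI}{\mathfrak{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\as}{\boldsymbol{\alpha}}
\newcommand{\bs}{\boldsymbol{\beta}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spin}{Spin}
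\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\title{Satellites and involutive knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the knot Floer complex of a knot in $S^3$, together with its conjugation map, determines the same data for every satellite of the knot, over the full ring $\bF_2[U,V]$. The same holds for any 3-manifold, or knot in a 3-manifold, built by gluing the knot exterior along its boundary. We show in fact that every pattern acts on maps between knot Floer complexes, compatibly with composition, conjugation and concordance. In particular, satellite operators descend to involutive local equivalence classes. These results hold for knots in $L$-space homology spheres. We show that the statement about local equivalence fails for a knot in the Brieskorn sphere $-\Sigma(2,3,7)$.
\end{abstract}

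\maketitle
\tableofcontents

\section{Introduction}

Knot Floer homology was introduced by Ozsv\'ath and Szab\'o \cite{OSKnots} and by Rasmussen \cite{Ras}. To a null-homologous knot $K$ in a closed oriented 3-manifold with a self-conjugate $\Spin^c$ structure, it assigns a bigraded, finitely generated, free chain complex $\CFK(K)$ over
\[
R=\bF[U,V],\qquad \bF=\bF_2.
\]
We put $\hU=UV$. Hendricks and Manolescu \cite{HM} defined a homotopy equivalence $\iota_K$ of $\CFK(K)$ which exchanges $U$ with $V$ and exchanges the two gradings. The pair $(\CFK(K),\iota_K)$ is the \emph{$\iota_K$-complex} of $K$.

An $R$-linear chain map between two such complexes is \emph{$\iota$-equivariant} if it commutes with the conjugation maps up to homotopy. It is \emph{local} if it is an isomorphism on homology after inverting $\hU$. Two $\iota_K$-complexes are \emph{homotopy equivalent} if there is a grading preserving, $\iota$-equivariant homotopy equivalence between them. They are \emph{locally equivalent} if there are grading preserving, $\iota$-equivariant local maps in both directions.

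The definition of $\iota_K$ involves a sequence of Heegaard moves, which makes it hard to follow through topological constructions. For connected sums, Zemke \cite{ZemSum} proved that
\begin{equation}\label{eq:sum}
\iota_{K\# K'}\simeq(\id|\id+\Phi|\Psi)(\iota_K|\iota_{K'})
\end{equation}
on $\CFK(K)\otimes_R\CFK(K')$. Here $|$ is the tensor product of maps, and $\Phi$ and $\Psi$ are the formal derivatives of the differential. Thus the $\iota_K$-complex of $K\# K'$ depends on $K$ only through the $\iota_K$-complex of $K$, and likewise for local equivalence classes. This gives a homomorphism from the concordance group $\mathcal{C}$ to a group $\frI_K$ of local equivalence classes.

Connected sum with $K'$ is the simplest satellite operation. If one forgets $\iota_K$, the complex of a knot in $S^3$ determines that of any satellite; see \cite{LOT} for the quotient $R/(UV)$ and \cite{ZemBordered,ZemGeneral} for $R$. With $\iota_K$, there are formulas for Dehn surgeries and their dual knots, due to Hendricks, Hom, Stoffregen and Zemke \cite{HHSZ,HHSZDual}. For general satellites, the strongest results we know of hold only modulo $UV$. Kang \cite{Kang} showed that satellites preserve local equivalence over $R/(UV)$, and Guth and Kang \cite{GK24} showed that they preserve $\iota$-equivariant splittings over $R/(UV)$.

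In this paper we extend the above consequences of \eqref{eq:sum} from connected sums to all satellite operations, over $R$, and at the level of homotopy type.

\subsection{The conjugation map on satellites}

Fix an oriented torus $T$ with a basis of curves $\mu,\lambda$.

\begin{define}\label{def:pattern}
A \emph{companion} is an oriented knot $K$ in an integer homology sphere which is an $L$-space, for example $S^3$. We identify the boundary of its exterior $E_K$ with $T$, so that $\mu$ is the meridian and $\lambda$ is the Seifert longitude.

A \emph{pattern} $P$ consists of a compact, connected, oriented 3-manifold $M$ with boundary $-T$, an oriented knot $k\subset M$ which is null-homologous in the Dehn filling $M(\lambda)$, and a spin structure on $M(\lambda)$. We write $P(K)$ for the knot $k$ in $M\cup_T E_K$.
\end{define}

The knot $P(K)$ is null-homologous. The spin structure on $M$ extends uniquely over $E_K$, and we take $\CFK(P(K))$ in the resulting $\Spin^c$ structure. The conditions on $P$ only ensure that $P(K)$ has an $\iota_K$-complex. There are three basic examples.
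\begin{itemize}
\item If $M$ is a solid torus with meridian $\mu$, then $P(K)$ is an ordinary satellite, such as a cable or a Whitehead double.
\item If we sum this solid torus and its core with a null-homologous knot $K'$ in any closed 3-manifold, then $P(K)=K\# K'$.
\item If $k$ is an unknot in a ball, we recover $\CF^-(M\cup_T E_K)$ with its involution $\iota$. This covers Dehn surgeries and splices.
\end{itemize}

\begin{thm}\label{thm:main}
Let $P$ be a pattern and let $K_1$ and $K_2$ be companions. If the $\iota_K$-complexes of $K_1$ and $K_2$ are homotopy equivalent, then so are those of $P(K_1)$ and $P(K_2)$. If the former are locally equivalent, then so are the latter.
\end{thm}

\subsection{Functoriality of satellite operations}

Theorem~\ref{thm:main} follows from a statement about maps. Let $\Mor(K_1,K_2)$ be the $\bF[\hU]$-module spanned by the homotopy classes of $R$-linear chain maps $\CFK(K_1)\to\CFK(K_2)$ of bidegree $(d,d)$ with $d$ even. These maps need not be $\iota$-equivariant or come from any cobordism.

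\begin{thm}\label{thm:functor}
For every pattern $P$ and all companions $K_1,K_2$ there is a degree preserving, $\bF[\hU]$-linear map
\[
\Mor(K_1,K_2)\to\Mor(P(K_1),P(K_2)),\qquad f\mapsto P(f),
\]
with the following properties.
\begin{enumerate}
\item $P(\id)=\id$ and $P(g\circ f)=P(g)\circ P(f)$.
\item $\iota_{P(K_2)}\circ P(f)\simeq P(\iota_{K_2}\circ f\circ\iota_{K_1}^{-1})\circ\iota_{P(K_1)}$.
\item If $f$ is homogeneous and local, then $P(f)$ is local.
\item If $A$ is a parametrized homology concordance from $K_1$ to $K_2$ and $P(A)$ is its satellite, then $P(F_A)=F_{P(A)}$.
\item If $P$ is connected sum with $K'$, then the K\"unneth equivalence identifies $P(f)$ with $f|\id$.
\end{enumerate}
\end{thm}

The maps $F_A$ and $F_{P(A)}$ in (4) are link cobordism maps; see Section~\ref{sec:concordance}. Thus two concordances which induce the same map on $\CFK$ have satellites which do as well. Guth and Kang \cite{GK26} recently showed how to compute $F_{P(A)}$ from $F_A$ over $R/(UV)$, up to conjugation.

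\subsection{Splittings, splices and the group $\frI_K$}

We record three consequences. The group $\frI_K$ is partially ordered by the existence of grading preserving, $\iota$-equivariant local maps. We write $\underline{V}_0$ for the involutive concordance invariant of \cite{HM}, and $-K$ for the concordance inverse of $K$.

\begin{cor}\label{cor:order}
Let $P$ be an ordinary satellite pattern. Then $[K]\mapsto[P(K)]$ is a well defined, order preserving map from the image of $\mathcal{C}\to\frI_K$ to itself. Moreover, for all knots $K_1,K_2\subset S^3$,
\[
\underline{V}_0\big(P(K_2)\#-P(K_1)\big)\le\underline{V}_0(K_2\#-K_1).
\]
\end{cor}

\begin{cor}\label{cor:split}
Let $P$ be a pattern and $K$ a companion. If the $\iota_K$-complex of $K$ is homotopy equivalent to a direct sum $\bigoplus_i(C_i,\iota_i)$, then that of $P(K)$ is homotopy equivalent to a direct sum $\bigoplus_i(C_i',\iota_i')$, in which the homotopy type of $(C_i',\iota_i')$ depends only on $P$ and $(C_i,\iota_i)$.
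\end{cor}

\begin{cor}\label{cor:splice}
Let $Y=E_{K_1}\cup_\phi E_{K_2}$ be any splice of two companions, with a spin structure $\frs$. The homotopy type of $(\CF^-(Y,\frs),\iota)$, and hence $\mathit{HFI}^-(Y,\frs)$, depends only on $\phi$, on $\frs|_T$, and on the $\iota_K$-complexes of $K_1$ and $K_2$. Its local equivalence class depends on the knots only through their classes in $\frI_K$.
\end{cor}

The first part of Corollary~\ref{cor:order} is the involutive analog of results of Kim and Park \cite{KP} and Sato \cite{Sato} on $\nu^+$-equivalence. The local classes of certain symmetric splices were computed in \cite{HSZ}.

\subsection{Examples}

Theorem~\ref{thm:main} allows one to replace a companion by a simpler one.

\begin{prop}\label{prop:thin}
Let $K\subset S^3$ be a thin knot, for example an alternating knot, and let $P$ be a pattern. The $\iota_K$-complex of $P(K)$ depends only on $P$, $\tau(K)$ and the Alexander polynomial of $K$. Let $K_0$ be the two-strand torus knot, possibly trivial, with $\tau(K_0)=\tau(K)$. Then $P(K)$ is locally equivalent to $P(K_0)$ if $K$ and $K_0$ have the same Arf invariant, and to $P(K_0\#4_1)$ otherwise.
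\end{prop}

The $L$-space hypothesis cannot be removed from Theorem~\ref{thm:functor} or from the second half of Theorem~\ref{thm:main}, even when reduced Floer homology has rank one.

\begin{prop}\label{prop:sharp}
There are a knot $K\subset-\Sigma(2,3,7)$ and a pattern $P$ with the following property. The $\iota_K$-complex of $K$ is locally equivalent to that of the unknot $O\subset S^3$, but those of $P(K)$ and $P(O)$ are not locally equivalent.
\end{prop}

\subsection{Further remarks}

The proof uses a pair-of-pants cobordism
\[
(M\cup E_{K_1})\sqcup(-E_{K_1}\cup E_{K_2})\longrightarrow M\cup E_{K_2}.
\]
It turns a Floer homology class of $-E_{K_1}\cup E_{K_2}$, which is zero surgery on $-K_1\#K_2$, into a map between the complexes of the two satellites. For the trivial pattern, we show that every element of $\Mor(K_1,K_2)$ comes from exactly one such class. That class then acts on every other pattern.

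Cobordisms of this kind appear in \cite{CFHH}, were applied to $d$-invariants of satellites in \cite{KKK}, and induce composition of bordered morphisms by work of Cohen \cite{Cohen}. The idea of using them to produce maps of knot Floer complexes, compatibly with conjugation, is due to Guth and Kang \cite{GK24}, who worked with bordered Floer homology modulo $UV$. Our Proposition~\ref{prop:iso} is a counterpart of the correspondence of endomorphisms in \cite{GK26}, which has a one-dimensional ambiguity. What we add is an argument in the minus theory, where parity removes the ambiguity, together with a direct action on arbitrary patterns which needs no bordered invariants. Formula \eqref{eq:sum} is an input to our proof.

Unlike \eqref{eq:sum}, our results do not give a closed formula for $\iota_{P(K)}$ for a general pattern. They show that it is determined by $(\CFK(K),\iota_K)$, and Theorem~\ref{thm:functor}(2) describes how it varies with $\iota_K$. A closed formula would presumably require an involutive link surgery formula; compare \cite{HMSZ}. We also do not decide whether the first half of Theorem~\ref{thm:main} holds in all homology spheres.

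\subsection{Organization}

Section~\ref{sec:background} states the results that we quote. In Section~\ref{sec:cobordisms} we construct the cobordisms and establish their formal properties. In Section~\ref{sec:iso} we treat the trivial pattern. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:main} and~\ref{thm:functor} and their corollaries, and Section~\ref{sec:examples} contains the examples.

\section{Background on the link Floer TQFT}\label{sec:background}

\subsection{The complexes}

All knots carry two basepoints $w$ and $z$. Our $\CFK$ is the complex called $\mathcal{CFL}^-$ in \cite{ZemSum}. Inverting $\hU$ gives the filtered complex $\mathcal{CFL}^\infty$, and filtered maps and homotopies of the latter correspond to maps and homotopies of $\CFK$. The variables $U$ and $V$ have bidegrees $(-2,0)$ and $(0,-2)$ with respect to $(\gr_w,\gr_z)$, and $\HF^-(S^3)$ has its generator in degree $0$. We write $H_e(C)$ for the homology of $C$ in bidegree $(e,e)$. Homotopies between maps which exchange $U$ and $V$ are required to exchange $U$ and $V$.

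The subcomplex $A_0(K)\subset\CFK(K)$ on which $\gr_w=\gr_z$ is a complex over $\bF[\hU]$. For an unknot in $Y$, the pair $(A_0,\iota_K)$ is $(\CF^-(Y,\frs),\iota)$. For a knot in a homology sphere, $\hU^{-1}\CFK(K)$ is homotopy equivalent to $\hU^{-1}R$ as a bigraded complex; see the proof of \cite[Lemma~2.13]{ZemSum}.

With respect to a basis of $\CFK(K)$, the Leibniz rule gives
\begin{equation}\label{eq:Phi}
\Phi=\partial\circ\tfrac{d}{dU}+\tfrac{d}{dU}\circ\partial,\qquad
\Psi=\partial\circ\tfrac{d}{dV}+\tfrac{d}{dV}\circ\partial.
\end{equation}
Hence $\Phi$ and $\Psi$ send cycles to boundaries, although they need not be null-homotopic over $R$.

\subsection{Maps associated to decorated link cobordisms}

A decorated link cobordism is a 4-dimensional cobordism $W$ with a properly embedded oriented surface $S$. The surface is cut by dividing arcs into subsurfaces $S_w$ and $S_z$, which contain the basepoints of the corresponding types. For $\frt\in\Spin^c(W)$, Zemke \cite[Theorems~A and~B]{ZemTQFT} defines an $R$-linear chain map $F_{W,S,\frt}$, which is a diffeomorphism invariant up to homotopy. The ends may be empty or disconnected, and disjoint unions correspond to tensor products over $R$. Product cobordisms induce the identity. The composition law reads
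\begin{equation}\label{eq:comp}
F_{W_2,S_2,\frt_2}\circ F_{W_1,S_1,\frt_1}\simeq\sum_{\frt|_{W_i}=\frt_i}F_{W_1\cup W_2,\,S_1\cup S_2,\,\frt}.
\end{equation}
If $\partial S$ consists of $n$ null-homologous knots and $\frt$ is torsion on $\partial W$, then $F_{W,S,\frt}$ shifts $\gr_w$ by
\begin{equation}\label{eq:grading}
\frac{c_1(\frt)^2-2\chi(W)-3\sigma(W)}{4}+\chi(S_w)-\frac n2.
\end{equation}
The shift of $\gr_z$ is obtained by replacing $\frt$ with $\frt-\PD[S]$ and $S_w$ with $S_z$ \cite{ZemGrading}.

We call $S$ a \emph{straight annulus} if it is an annulus with two dividing arcs, both running from the incoming end to the outgoing end. The following is implicit in \cite[Section~7]{ZemSum}.

\begin{lem}\label{lem:annulus}
Suppose $S$ is a straight annulus between null-homologous knots, and $\bar\frt+\PD[S]=\frt$. Then $F_{W,S,\frt}$ is $\iota$-equivariant.
\end{lem}

\begin{proof}
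By definition, $\iota_K$ is the tautological conjugation map $\eta$ followed by a half twist along the knot. Let $\bar S$ denote $S$ with $S_w$ and $S_z$ exchanged. Conjugation invariance \cite[Theorem~1.3]{ZemSum} states that
\[
\eta\circ F_{W,S,\frt}\simeq F_{W,\bar S,\bar\frt+\PD[S]}\circ\eta.
\]
Adding a half twist at the outgoing end of $\bar S$ gives the same decoration, up to isotopy, as adding one at the incoming end of $S$.
\end{proof}

The \emph{connected sum cobordism} from $(Y,K)\sqcup(Y',K')$ to $(Y\#Y',K\#K')$ is a 1-handle containing a band. It has three dividing arcs. One joins $K$ to $K'$ along the core of the band, and the other two are vertical. There are two positions for the feet of the band relative to the basepoints, which are exchanged by interchanging $K$ and $K'$.

\begin{thm}[{\cite[Theorem~1.1 and Proposition~5.1]{ZemSum}}]\label{thm:sum}
For null-homologous knots and self-conjugate $\Spin^c$ structures, the connected sum cobordism induces a grading preserving homotopy equivalence $G$. The reversed cobordism induces a homotopy inverse. Moreover
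\[
\iota_{K\#K'}\circ G\simeq G\circ(\id|\id+\Xi)(\iota_K|\iota_{K'}),
\]
where $\Xi$ is $\Phi|\Psi$ or $\Psi|\Phi$, according to the position of the feet.
\end{thm}

\subsection{Zero surgery}

Let $J$ be a knot in an integer homology sphere $Y$. Let $Z=Y_0(J)$, with its torsion $\Spin^c$ structure $\frs_0$. Let $\gamma\subset Z$ be the dual knot, framed by the meridian of $J$, and let $O\subset Z$ be a small meridian of $\gamma$. Surgery on $\gamma$ turns $(Z,O)$ into $(Y,J)$. The 2-handle cobordism $W_\gamma$ contains the straight annulus $[0,1]\times O$, and restriction $H^2(W_\gamma)\to H^2(Z)$ is an isomorphism. So we obtain a single map
\[
F_\gamma\colon\CFK(Z,O,\frs_0)\to\CFK(Y,J).
\]
By \eqref{eq:grading} it has bidegree $(-\frac12,-\frac12)$. In particular it restricts to a map $\CF^-(Z,\frs_0)\to A_0(J)$.

\begin{thm}[{\cite[Section~4.8]{OSInteger}, \cite[Theorem~1.1 and Section~1.2]{ZemGeneral}}]\label{thm:cone}
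After tensoring with $\bF[[\hU]]$, there is an exact triangle
\[
\cdots\to\HF^-(Y)\to\HF^-(Z,\frs_0)\xrightarrow{\ \pi\ }H_*(A_0(J))\to\HF^-(Y)\to\cdots,
\]
in which $\pi=r\cdot F_\gamma$ for some $r\in\bF[[\hU]]$.
\end{thm}

The triangle is the summand of the mapping cone formula belonging to $\frs_0$. Since the description of $\pi$ matters to us, we explain how to read it off from \cite{ZemGeneral}. Take a diagram $(\Sigma,\as,\bs_0,w,z)$ for $(Y,J)$ in which $w$ and $z$ lie on either side of a meridian belonging to $\bs_0$. Form $\bs_\lambda$ by replacing this meridian with a Seifert longitude. The main theorem of \cite{ZemGeneral} is an equivalence from $\bs_\lambda$ to a two-term twisted complex $\bs_0^{E_0}\to\bs_1^{E_1}$. Applying $\CF^-(\as,-)$ gives the mapping cone formula, whose first term is the completion of $\CFK(Y,J)$.

The equivalence is constructed in a genus one summand of $\Sigma$, where the meridian and the longitude meet once, and is extended by top degree generators. Its component in $\bs_0^{E_0}$ is therefore a multiple of the top degree generator $\Theta^+$ of $(\Sigma,\bs_\lambda,\bs_0,w,z)$. So $\pi$ is a multiple of the map which counts triangles on $(\Sigma,\as,\bs_\lambda,\bs_0)$ with input $\Theta^+$ and weights $U^{n_w}V^{n_z}$. The diagram $(\Sigma,\as,\bs_\lambda,w,z)$ represents $(Z,O)$, and the triple represents surgery on $\gamma$. This count is thus the definition of $F_\gamma$.

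\section{Link cobordisms and gluing along tori}\label{sec:cobordisms}

\subsection{The decorated link cobordisms}

Write $I=[0,1]$. Fix points $p,q\in T$ just to either side of $\mu$, and a short arc $\ell$ which joins them and crosses $\mu$ once. A \emph{piece} is a compact, connected, oriented 3-manifold $N$ with $\partial N=T$, together with a properly embedded arc $a$ from $p$ to $q$ and an interior point $m\in a$. Two pieces $N_i$ and $N_j$ determine a closed 3-manifold containing a knot:
\[
Y_{ij}=-N_i\cup(I\times T)\cup N_j,\qquad L_{ij}=-a_i\cup(I\times\{p,q\})\cup a_j.
\]
The basepoints are $w=(\frac12,p)$ and $z=(\frac12,q)$.

A companion $K$ gives a piece with $N=E_K$, where $a$ is obtained by pushing $\ell$ into a collar of $T$. A pattern gives a piece with $N=-M$. Here we isotope $k$, once and for all, so that it meets $T$ in $\ell$, and we let $a$ be the rest of $k$.

From now on $N_0$ is the piece of a pattern $P$, and $N_1,N_2,N_3$ are the pieces of companions $K_1,K_2,K_3$. Then $(Y_{0i},L_{0i})$ is $P(K_i)$. For $1\le i<j$, the knot $L_{ij}$ is an unknot, and $H_1(Y_{ij})\cong\Z$ is generated by $\mu$.

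Exactly two spin structures on $T$ extend over a knot exterior in a homology sphere. They are the two which extend over the solid torus with meridian $\lambda$, and each extends uniquely. Hence the spin structure of $P$ determines one on each $N_i$ and each $Y_{ij}$. Let $C_{ij}=\CFK(Y_{ij},L_{ij})$, taken in the induced $\Spin^c$ structure, and let $\iota_{ij}$ be its conjugation map. For $i\ge1$ this $\Spin^c$ structure is the unique torsion one, so $C_{ij}$ does not depend on $P$.

For $n=2$ or $3$, let $\Delta$ be a polygon with consecutive sides $e_0,c_{01},e_1,c_{12},\dots,e_n,c_{n0}$. Define
\[
W_{0\cdots n}=(\Delta\times T)\cup\bigcup_{i}(e_i\times N_i),\qquad
S_{0\cdots n}=(\Delta\times\{p,q\})\cup\bigcup_{i}(e_i\times a_i).
\]
This is a cobordism from $Y_{01}\sqcup\dots\sqcup Y_{n-1,n}$ to $Y_{0n}$, with one boundary component for each side $c_{ij}$. The surface is a sphere with $n+1$ holes. We decorate it by the arcs $e_i\times\{m_i\}$. These cut it into a disk $S_w$ containing $\Delta\times\{p\}$ and a disk $S_z$ containing $\Delta\times\{q\}$. We define $W_{ijk}$ in the same way for any $i<j<k$. The spin structures on the pieces glue to one on each of these cobordisms, and we always use the induced $\Spin^c$ structure.

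\begin{lem}\label{lem:homology}
Let $(W,S)$ be one of these cobordisms, with incoming boundary $\partial_-W$. Then restriction $H^2(W;\Z)\to H^2(\partial_-W;\Z)$ is injective. Moreover $\chi(W)=\sigma(W)=0$ and $\PD[S]=0$.
\end{lem}

\begin{proof}
We treat $W_{0\cdots n}$; the other cases differ only in notation. Collapsing $\Delta$ gives a homotopy equivalence from $W$ to the union of the pieces along $T$. This union is
\[
Y_{01}\cup_{N_1}Y_{12}\cup_{N_2}\cdots\cup_{N_{n-1}}Y_{n-1,n},
\]
so $\chi(W)=0$. For $i\ge1$ the map $H^1(Y_{i,i+1})\to H^1(N_i)$ is onto. Injectivity follows by applying the Mayer--Vietoris sequence to one union at a time.

Consequently $H^2(W,\partial W)\to H^2(W)$ is zero, so the intersection form vanishes. Finally, $\PD[S]$ restricts to zero on $\partial_-W$, because the knots there are null-homologous.
\end{proof}

Thus a $\Spin^c$ structure on $W$ is determined by its restriction to $\partial_-W$. In particular, the sum in \eqref{eq:comp} has a single term for any decomposition of $W$. Let
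\[
F_{ijk}\colon C_{ij}\otimes_RC_{jk}\to C_{ik}
\]
be the map induced by $W_{ijk}$. By \eqref{eq:grading}, it has bidegree $(-\frac12,-\frac12)$. The map $F_{123}$ does not depend on $P$.

\begin{define}
Let
\[
\cH(K_1,K_2)=\bigoplus_{d\in2\Z}H_{d+1/2}(C_{12}).
\]
For a cycle $\xi$ representing an element of this module, define
\[
\Lambda_P(\xi)=F_{012}(-\otimes\xi)\colon\CFK(P(K_1))\to\CFK(P(K_2)).
\]
\end{define}

Homologous cycles give homotopic maps. We therefore obtain an $\bF[\hU]$-linear map
\[
\Lambda_P\colon\cH(K_1,K_2)\to\Mor(P(K_1),P(K_2)),
\]
which sends degree $d+\frac12$ to degree $d$. Its domain does not depend on $P$.

\subsection{Composition}

For $\xi\in\cH(K_1,K_2)$ and $\xi'\in\cH(K_2,K_3)$, put
\[
\xi\cdot\xi'=F_{123}(\xi\otimes\xi')\in\cH(K_1,K_3).
\]

\begin{lem}\label{lem:assoc}
For every pattern, $\Lambda_P(\xi')\circ\Lambda_P(\xi)=\Lambda_P(\xi\cdot\xi')$.
\end{lem}

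\begin{proof}
Cut the octagon defining $W_{0123}$ along an arc from $e_0$ to $e_2$. This decomposes the decorated cobordism as $W_{012}$ followed by $W_{023}$. Cutting instead from $e_1$ to $e_3$ decomposes it as $W_{123}$ followed by $W_{013}$. By \eqref{eq:comp} and Lemma~\ref{lem:homology},
\[
F_{023}\circ(F_{012}|\id)\simeq F_{013}\circ(\id|F_{123}).
\]
Insert cycles representing $\xi$ and $\xi'$ in the last two factors.
\end{proof}

\subsection{Concordances and connected sums}\label{sec:concordance}

A \emph{parametrized homology concordance} from $K_1$ to $K_2$ is an annulus $A$ joining them in an integer homology cobordism, with an identification $\nu(A)\cong I\times S^1\times D^2$ extending those chosen at the ends. Its exterior $X_A$ is a homology circle with boundary $Y_{12}$. The satellite $P(A)$ is the annulus $I\times k$ in the homology cobordism $(I\times M)\cup X_A$. We decorate $A$ and $P(A)$ by two arcs of the form $I\times\{\mathrm{pt}\}$, and write $F_A$ and $F_{P(A)}$ for the induced maps.

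\begin{lem}\label{lem:conc}
There is a class $\xi_A\in H_{1/2}(C_{12})$, independent of $P$, such that $\Lambda_P(\xi_A)=F_{P(A)}$ for every pattern $P$.
\end{lem}

\begin{proof}
Let $a$ be the arc obtained by pushing $\ell$ into a collar of $T$. A collar of $I\times T$ in $X_A$ contains the disk $D=I\times a$, which we decorate by $I\times\{m\}$. Its boundary is $L_{12}$. View $(X_A,D)$ as a cobordism from the empty set, with its unique $\Spin^c$ structure, and put $\xi_A=F_{X_A,D}(1)$. By \eqref{eq:grading}, this class has bidegree $(\frac12,\frac12)$.

Glue $(X_A,D)$ to $W_{012}$ along $Y_{12}$. The sets $e_1\times N_1$ and $e_2\times N_2$ become collars on the two ends of $X_A$. The hexagon becomes a rectangle, with $e_1\cup c_{12}\cup e_2$ as one side. The result is therefore $(I\times M)\cup X_A$, containing $P(A)$ with its two dividing arcs. A $\Spin^c$ structure on a homology cobordism is determined by its restriction to one end. Hence \eqref{eq:comp} gives the claim.
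\end{proof}

The \emph{trivial pattern} is the core of the solid torus with meridian $\mu$. For this pattern we identify $P(K)$ with $K$ and $P(A)$ with $A$, by a fixed isotopy supported near the solid torus. We write $\Lambda$ for its map $\Lambda_P$.

\begin{lem}\label{lem:sumpattern}
If $P$ is connected sum with $K'\subset Y'$, then $\Lambda_P(\xi)\circ G\simeq G\circ(\Lambda(\xi)|\id)$.
\end{lem}

\begin{proof}
Let $N_0$ be the piece of the trivial pattern. We obtain the piece $N_0'$ of $P$ by summing with $-(Y',K')$ at $m_0$. The connected sum cobordism gives a decorated cobordism $B$ from $N_0\sqcup-Y'$ to $N_0'$, which is a product near $T$. Before inserting $\xi$, each side of the claimed relation is induced by the cobordism obtained from $W_{012}$ by replacing $e_0\times N_0$ with $B$. The two descriptions differ only by collars. As in Lemma~\ref{lem:homology}, a $\Spin^c$ structure on this cobordism is determined by its restriction to the incoming boundary. Now apply \eqref{eq:comp}.
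\end{proof}

\subsection{Conjugation}

The map $\iota_{12}$ acts on $\cH(K_1,K_2)$, since it exchanges the two gradings.

\begin{lem}\label{lem:conj}
For every pattern and every $\xi\in\cH(K_1,K_2)$,
\[
\iota_{P(K_2)}\circ\Lambda_P(\xi)\simeq\Lambda_P(\iota_{12}\xi)\circ\iota_{P(K_1)}.
\]
\end{lem}

\begin{proof}
The dividing arc $e_1\times\{m_1\}$ joins the two incoming components of $W_{012}$. A regular neighborhood of this arc together with the incoming boundary is the connected sum cobordism. In its complement $W'$, the surface is a straight annulus $S'$, whose dividing arcs lie along $e_0\times\{m_0\}$ and $e_2\times\{m_2\}$. Thus $F_{012}\simeq F_{W',S'}\circ G$.

The $\Spin^c$ structure on $W'$ is self-conjugate, and $\PD[S']=0$ by Lemma~\ref{lem:homology}. So $F_{W',S'}$ is $\iota$-equivariant by Lemma~\ref{lem:annulus}. Theorem~\ref{thm:sum} now gives
\[
\iota_{02}\circ F_{012}\simeq F_{012}\circ(\id|\id+\Xi)(\iota_{01}|\iota_{12}).
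\]

Insert a cycle $\xi$ in the second factor. The term $\id|\id$ contributes $\Lambda_P(\iota_{12}\xi)\circ\iota_{01}$. Suppose $\Xi=\Phi|\Psi$; the other case is the same. By \eqref{eq:Phi}, we have $\Psi\iota_{12}\xi=\partial\zeta$ for some chain $\zeta$. The remaining term is then
\[
x\mapsto F_{012}(\Phi\iota_{01}x\otimes\partial\zeta).
\]
It is null-homotopic by way of $x\mapsto F_{012}(\Phi\iota_{01}x\otimes\zeta)$.
\end{proof}

\section{Maps of knot Floer complexes and zero surgeries}\label{sec:iso}

In this section we show that $\Lambda$ is an isomorphism. This is the only place where the $L$-space hypothesis enters.

\begin{lem}\label{lem:zero}
Let $J$ be a knot in an integer homology sphere $L$-space $Y$, and let $Z=Y_0(J)$. For every even $d$, the map
\[
F_\gamma\colon\HF^-_{d+1/2}(Z,\frs_0)\to H_d(A_0(J))
\]
is an isomorphism.
\end{lem}

\begin{proof}
Since $b_1(Z)=1$, the module $\HF^\infty(Z,\frs_0)$ is nonzero in every degree in $\frac12+\Z$ \cite[Theorem~10.1]{OSProperties}. The module $H_*(A_0(J))$ has rank one, and it vanishes in all sufficiently negative odd degrees. The module $\HF^-(Y)$ is free of rank one.

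Consider the triangle of Theorem~\ref{thm:cone}. If the map $H_*(A_0(J))\to\HF^-(Y)$ were nonzero, it would be an isomorphism after inverting $\hU$. Then $\HF^-(Z,\frs_0)$ would be torsion, which is false. So this map is zero. Hence $\pi=r\cdot F_\gamma$ is onto, and its kernel is isomorphic to the completion of $\HF^-(Y)$. By Nakayama's lemma, $r$ is a unit.

Completion is exact and faithful on finitely generated graded $\bF[\hU]$-modules. Therefore the uncompleted map $F_\gamma\colon\HF^-(Z,\frs_0)\to H_*(A_0(J))$ is onto, and its kernel is a cyclic graded module. The degrees of such a module lie in a single coset of $2\Z$.

For sufficiently negative odd $d$, the group $\HF^-_{d+1/2}(Z,\frs_0)$ is nonzero and maps to $H_d(A_0(J))=0$. So the coset is $\frac32+2\Z$. It follows that $F_\gamma$ is injective in the degrees $\frac12+2\Z$.
\end{proof}

\begin{prop}\label{prop:iso}
For all companions $K_1$ and $K_2$, the map $\Lambda\colon\cH(K_1,K_2)\to\Mor(K_1,K_2)$ is an isomorphism.
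\end{prop}

\begin{proof}
Let $N_0$ be the piece of the trivial pattern, so that $C_{0i}=\CFK(K_i)$. We factor $\Lambda$ as a composition of three isomorphisms.

\emph{Step 1: duality.} Let $C_{01}'=\CFK(-Y_{01},-L_{01})$. By regarding both ends of the product cobordism as incoming, or both as outgoing, we obtain maps
\[
\ev\colon C_{01}\otimes_RC_{01}'\to R,\qquad\coev\colon R\to C_{01}'\otimes_RC_{01}.
\]
They preserve gradings by \eqref{eq:grading}. By \eqref{eq:comp}, the maps $(\ev|\id)(\id|\coev)$ and $(\id|\ev)(\coev|\id)$ are homotopic to the identity. Hence
\[
\delta\colon H_*(C_{01}'\otimes_RC_{02})\to H_*\Hom_R(C_{01},C_{02}),\qquad\delta(y)=(\ev|\id)(-\otimes y),
\]
is a graded isomorphism, with inverse $f\mapsto(\id|f)\coev(1)$.

Let $W^\dagger$ be $W_{012}$ regarded as a cobordism from $Y_{12}$ to $-Y_{01}\sqcup Y_{02}$. The composition law gives $\Lambda=\delta\circ F_{W^\dagger}$.

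\emph{Step 2: a handle decomposition of $W^\dagger$.} The subset
\[
(\Delta\times T)\cup(e_1\times N_1)\cup(e_2\times N_2)
\]
is a collar of $Y_{12}$, and it meets the surface in a collar of $L_{12}$. We obtain $W^\dagger$ by attaching $e_0\times N_0$ to it.

The solid torus $N_0$ is built from $T$ by attaching a 2-handle $h_2$ along $\mu$, away from $p$ and $q$, and then a 3-handle $h_3$. We may take $a_0$ to be an unknotted arc in the ball $h_3$. Indeed, $\ell$ crosses $\mu$ once, so the union of $\ell$ with such an arc is isotopic to the core of $N_0$.

The product $e_0\times h_2$ is a 4-dimensional 2-handle, attached along a curve $\gamma=\{\mathrm{pt}\}\times\mu$ disjoint from $L_{12}$. The knot $L_{12}$ bounds the disk formed from $I\times\ell$ and the two half-disks along which $\ell$ was pushed to $a_1$ and $a_2$. This disk meets $\gamma$ once, so $L_{12}$ is a meridian of $\gamma$.

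The product $e_0\times h_3$ is a 3-handle containing the band $e_0\times a_0$, with the dividing arc $e_0\times\{m_0\}$ as its cocore. This part of $W^\dagger$ is a reversed connected sum cobordism. In particular, the level between the two handles is
\[
(Y,J)=(-Y_{01},-L_{01})\#(Y_{02},L_{02}).
\]

\emph{Step 3: conclusion.} The manifold $Y$ is an integer homology sphere and an $L$-space. Since $L_{12}$ is a meridian of $\gamma$, the knot $J$ is isotopic to the dual knot of the surgery on $\gamma$. So $Y_{12}$ is an integer surgery on $J$. It is the zero surgery, because $b_1(Y_{12})=1$. Thus the 2-handle induces the map $F_\gamma$ of Lemma~\ref{lem:zero}, and
\[
\Lambda=\delta\circ G^{-1}\circ F_\gamma.
\]
The map $F_\gamma$ is an isomorphism from $\cH(K_1,K_2)$ to $\bigoplus_{d\in2\Z}H_d(\CFK(Y,J))$. By Theorem~\ref{thm:sum} and Step~1, the map $\delta\circ G^{-1}$ is an isomorphism from the latter module to $\Mor(K_1,K_2)$.
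\end{proof}

\section{The map $\iota_K$ on satellites}\label{sec:proofs}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{thm:functor}]
Using Proposition~\ref{prop:iso}, define
\[
P(f)=\Lambda_P(\Lambda^{-1}f).
\]
This is $\bF[\hU]$-linear in $f$ and preserves degrees. We verify each property by applying the corresponding lemma twice, first to the trivial pattern and then to $P$.

For (4), Lemma~\ref{lem:conc} gives $\Lambda^{-1}F_A=\xi_A$, and then $P(F_A)=\Lambda_P(\xi_A)=F_{P(A)}$. Taking $A$ to be a product shows that $P(\id)=\id$.

For the rest of (1), put $\xi=\Lambda^{-1}f$ and $\xi'=\Lambda^{-1}g$. Lemma~\ref{lem:assoc} gives $\Lambda^{-1}(g\circ f)=\xi\cdot\xi'$, and then
\[
P(g\circ f)=\Lambda_P(\xi\cdot\xi')=P(g)\circ P(f).
\]

For (2), Lemma~\ref{lem:conj} gives $\Lambda^{-1}(\iota_{K_2}f\iota_{K_1}^{-1})=\iota_{12}\xi$, and then
\[
\iota_{P(K_2)}\circ P(f)\simeq\Lambda_P(\iota_{12}\xi)\circ\iota_{P(K_1)}=P(\iota_{K_2}f\iota_{K_1}^{-1})\circ\iota_{P(K_1)}.
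\]

Property (5) is Lemma~\ref{lem:sumpattern}.

Finally, suppose that $f$ is homogeneous and local. Both $\hU^{-1}\CFK(K_i)$ are homotopy equivalent to $\hU^{-1}R$, so $f$ becomes a homotopy equivalence after inverting $\hU$. The complexes are finitely generated, so we may clear denominators in a homotopy inverse and in the homotopies. This gives $g\in\Mor(K_2,K_1)$ and $n\ge0$ with
\[
g\circ f=\hU^n\id,\qquad f\circ g=\hU^n\id.
\]
By (1) and linearity, $P(g)$ and $P(f)$ satisfy the same relations. So $P(f)$ is local, which proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $f$ is $\iota$-equivariant, then $\iota_{K_2}f\iota_{K_1}^{-1}\simeq f$. So $P(f)$ is $\iota$-equivariant by Theorem~\ref{thm:functor}(2). If $f$ preserves gradings, then so does $P(f)$. If in addition $f$ is a homotopy equivalence, then $P(f^{-1})$ is a homotopy inverse to $P(f)$, by (1). This proves the first statement. For the second, apply (3) to the local maps in both directions.
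\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
We have just seen that $P$ preserves $\iota$-equivariant local maps and their degrees. This gives the first statement.

By \cite[Lemma~8.1(a)]{ZemSum}, the number $\underline{V}_0(J)$ is the least $n$ for which there is an $\iota$-equivariant local map $R\to\CFK(J)$ of bidegree $(-2n,-2n)$. Tensoring with an identity map preserves $\iota$-equivariant local maps, by the proof of \cite[Lemma~2.15]{ZemSum}. Also, $K_1\#-K_1$ is locally equivalent to the unknot. Tensoring with $\CFK(K_1)$ in one direction, and with $\CFK(-K_1)$ in the other, we find that $\underline{V}_0(K_2\#-K_1)$ is the least $n$ for which there is an $\iota$-equivariant local map
\[
\CFK(K_1)\to\CFK(K_2)
\]
of bidegree $(-2n,-2n)$. Apply $P$ to such a map.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
The splitting gives orthogonal, $\iota$-equivariant idempotents $\epsilon_i\in\Mor(K,K)$ of degree zero whose sum is the identity. By Theorem~\ref{thm:functor}, the $P(\epsilon_i)$ have the same properties.

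The grading preserving endomorphisms of $\CFK(P(K))$ form a finite ring. So some power of a chain map representing $P(\epsilon_i)$ is a strict idempotent, and it lies in the same homotopy class. Let $C_i'$ be its image. The inclusions give a homotopy equivalence $\bigoplus_iC_i'\simeq\CFK(P(K))$, under which $\iota_{P(K)}$ is diagonal up to homotopy.

Suppose that $(C_i,\iota_i)$ is also a summand of the $\iota_K$-complex of a companion $K'$, with idempotent $\epsilon'$. The inclusions and projections give $\iota$-equivariant maps $u\in\Mor(K,K')$ and $v\in\Mor(K',K)$ with $vu=\epsilon_i$ and $uv=\epsilon'$. Then $P(u)$ and $P(v)$ induce inverse $\iota$-equivariant homotopy equivalences between the images of $P(\epsilon_i)$ and $P(\epsilon')$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:splice}]
Regard $E_{K_1}$, with an unknot in a ball and with its boundary parametrized by $\phi$, as a pattern. Apply Theorem~\ref{thm:main} to change $K_2$, and restrict the resulting maps to $A_0$. Then exchange the roles of the two knots. At each stage the spin structure is determined by its restriction to $T$.
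\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Satellites of thin knots}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
The complex of a thin knot is the direct sum of a staircase, determined by $\tau$, and some number $n$ of squares, whose gradings are determined by $\tau$ and the Alexander polynomial \cite{Petkova}. By \cite[Proposition~8.1]{HM}, after a change of basis $\iota_K$ takes a standard form which depends only on this decomposition. The first claim follows from Theorem~\ref{thm:main}.

In the standard form, all but at most one of the squares are grouped in pairs, each of which is an $\iota$-invariant summand. If $n$ is odd, the remaining square is coupled to the staircase in a way which depends only on $\tau$. Squares become acyclic after inverting $\hU$. So the local class of $K$ depends only on $\tau$ and the parity of $n$.

We have $\det K=2|\tau|+1+4n$, and the Arf invariant vanishes exactly when $\det K\equiv\pm1\pmod8$. For fixed $\tau$, the Arf invariant therefore determines the parity of $n$. The knots $K_0$ and $K_0\#4_1$ are alternating, have the same $\tau$ as $K$, and have different Arf invariants. Hence $K$ is locally equivalent to the one which shares its Arf invariant. Now apply Theorem~\ref{thm:main}.
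\end{proof}

For example, suppose that $K$ is thin, that $\tau=\tau(K)\ge1$, and that $K$ has the same Arf invariant as $T_{2,2\tau+1}$. For coprime integers $m\ge2$ and $n\ge m(2\tau-1)$, the $(m,n)$-cable of $T_{2,2\tau+1}$ is an $L$-space knot \cite{Hedden}. Its $\iota_K$-complex is the staircase determined by its Alexander polynomial, with $\iota_K$ acting by reflection \cite[Section~7]{HM}. By Proposition~\ref{prop:thin}, this staircase represents the class of the $(m,n)$-cable of $K$ in $\frI_K$.

\subsection{A knot in $-\Sigma(2,3,7)$}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $J$ be the left handed trefoil. Let $Y=S^3_{+1}(J)=-\Sigma(2,3,7)$, and let $K\subset Y$ be the dual knot. Then $Y_{1/n}(K)=S^3_{1/(n+1)}(J)$, so
\[
Y_{+1}(K)=-\Sigma(2,3,13),\qquad Y_{-1}(K)=S^3,\qquad Y_{-1/2}(K)=\Sigma(2,3,5).
\]

Consider the trace of $-1$ surgery on $K$, and the reversed trace of $+1$ surgery. These are cobordisms
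\[
Y\to Y_{-1}(K),\qquad Y_{+1}(K)\to Y.
\]
Each has $b_1=0$ and intersection form $(-1)$. In each, puncture the core of the 2-handle and join the puncture to the surgered end by a tube. This gives a straight annulus $S$ between $K$ and an unknot, and $\PD[S]$ generates $H^2$.

Choose $\frt$ with $c_1(\frt)=\PD[S]$. Then $\bar\frt+\PD[S]=\frt$, so the induced map is $\iota$-equivariant by Lemma~\ref{lem:annulus}. It preserves both gradings by \eqref{eq:grading}. After setting $V=1$ it becomes the Ozsv\'ath--Szab\'o cobordism map \cite[Theorem~C]{ZemTQFT}. This is an isomorphism on $\HF^\infty$, because the cobordism is negative definite with $b_1=0$ \cite[Section~9]{OSAbsolute}. So both maps are local.

The manifold $\Sigma(2,3,13)$ bounds a contractible 4-manifold \cite{AK}. This gives a homology concordance from the unknot in $S^3$ to the unknot in $Y_{+1}(K)$, which likewise induces a grading preserving, $\iota$-equivariant local map. Altogether we have grading preserving, $\iota$-equivariant local maps
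\[
R\to\CFK(Y,K)\to R.
\]
So $K$ is locally equivalent to the unknot $O\subset S^3$.

Let $P$ be the solid torus of slope $-1/2$, containing an unknot in a ball. Then $P(K)$ is an unknot in $\Sigma(2,3,5)$, and $P(O)$ is an unknot in $S^3$. These manifolds have $d$-invariants $2$ and $0$, so the two complexes are not locally equivalent.
\end{proof}

\end{document}
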